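# Stability and complete extremal metrics on the complement of a smooth toric divisor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a smooth invariant divisor in a compact toric Kähler manifold $X$. We give necessary and sufficient conditions, in terms of the moment polytope, for $X\setminus Z$ to carry an invariant extremal metric of Poincaré type. For smooth $Z$, this proves the conjecture of Apostolov, Auvray and Sektnan on every toric surface. It also proves it in every dimension when stability is tested on continuous convex functions. The result is a special case of an existence criterion that also produces complete extremal metrics not of Poincaré type.

## 1. Introduction

Let $P=\{l_j\ge0\}\subset\mathbb R^n$, $n\ge2$, be the Delzant polytope of a toric Kähler manifold $(X,[\omega_0])$, with facets $F_j$. Let $F=\bigcup_{i\in I}F_i$ be a union of pairwise disjoint facets, and let $Z\subset X$ be the corresponding smooth divisor. Integrals over faces use the lattice measures. For a function $a$ on $P$ put
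$$\mathcal L_a(f)=\int_{\partial P\setminus F}f-\int_Paf,\qquad \mathcal B_{a,i}(f)=\int_{\partial F_i}f-\int_{F_i}af .$$
Let $A$ be the affine function for which $\mathcal L_A$ vanishes on affine functions. Define $A_i$ on $F_i$ in the same way from $\mathcal B_{A_i,i}$.

A functional is **stable** if it vanishes on affine functions and is positive on all other continuous convex functions. It is **PL-stable** if this holds for piecewise linear convex functions.

### Previous results

Donaldson [D1, Conj. 7.2.3] conjectured that PL-stability of $\mathcal L_A$ yields a complete extremal metric on $X\setminus Z$. Refining a conjecture of Székelyhidi [Sz], Apostolov, Auvray and Sektnan [AAS, Conj. 4.12] conjectured that there is one of Poincaré type provided that:

1. $\mathcal L_A$ is PL-stable;
2. each $\mathcal B_{A_i,i}$ is PL-stable;
3. each $A_i-A|_{F_i}$ is a positive constant.

Using Auvray's work [Au], they showed that these conditions are necessary. Their main theorem proves sufficiency on Hirzebruch surfaces. It also shows that the complement of a fibre carries a complete extremal metric that is not of Poincaré type.

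The existence results I know come from explicit formulas, notably on triangles and quadrilaterals [ACG, Se1, AAS], or from gluing [Se2, Fe]. Other work treats uniqueness [Xu], approximation of a given cusp metric by cone metrics [Ao], the J-equation [CX], and the K-energy [Xi]. The 2026 paper [Xi] still poses existence as a conjecture. For the compact case $Z=\emptyset$, see [D2, CLS, CC, LLS].

### New results

A *potential* is a function $u$ such that $u-\sum_{j\notin I}l_j\log l_j$ is smooth on $P\setminus F$, and $u$ has positive definite Hessian on the interior of each face not contained in $F$, including $P$. Write $u^*$ for its Legendre transform, and
$$H_u=(D^2u)^{-1},\qquad S(u)=-(H_u^{jk})_{jk},\qquad \omega_u=i\partial\bar\partial\,u^*(\log|z_1|^2,\dots,\log|z_n|^2).$$
The scalar curvature of $\omega_u$ is $2S(u)$, so $\omega_u$ is extremal when $S(u)$ is affine. The potential used in [AAS] is $u/2$.

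Given positive affine functions $\alpha_i$ on $F_i$, extended affinely to $P$, call $u$ a *cusp potential of type* $(\alpha_i)$ if $u+\sum_{i\in I}\alpha_i\log l_i$ is bounded and
$$D^2u\asymp\sum_{j\notin I}\frac{dl_j^2}{l_j}+\sum_{i\in I}\frac{dl_i^2}{l_i^2}.\tag{1}$$
Then $\omega_u$ extends to a Kähler metric of finite volume on $X\setminus Z$. It is complete because each $|d\log l_i|$, $i\in I$, is bounded.

**Theorem A.** *An extremal cusp potential of type $(\alpha_i)$ exists if and only if*

* **(S1)** *$\mathcal L_A$ is stable, and*
* **(S2)** *for each $i\in I$, the functional $f\mapsto\mathcal B_{A,i}(\alpha_if)-2\int_{F_i}f$ is stable.*

*The type is then unique, and the potential is unique up to an affine function. The metric has bounded curvature. It is the limit, smoothly on compact sets, of extremal metrics with cone angle $2\pi/k$ along $Z$ as $k\to\infty$.*

**Theorem B.** *$X\setminus Z$ has a torus-invariant extremal metric of Poincaré type in $[\omega_0]$, in the sense of [AAS, Def. 1.1], if and only if $\mathcal L_A$ and all the $\mathcal B_{A_i,i}$ are stable and each $A_i-A|_{F_i}$ is a positive constant. This is the case of Theorem A in which all $\alpha_i$ are constant.*

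**Theorem C.** *Let $n=2$, and let $L_i$ be the lattice length of $F_i$.*

*(a) An invariant extremal metric of Poincaré type exists if and only if $\mathcal L_A$ is PL-stable and each $A|_{F_i}$ is a constant less than $2/L_i$. So the conjecture of [AAS] holds as stated for every smooth invariant divisor on every toric surface.*

*(b) An extremal cusp potential exists if and only if $\mathcal L_A$ is PL-stable and, for each $i\in I$, the values $e_0,e_1$ of $1-L_iA/6$ at the ends of $F_i$ satisfy*
$$e_0,e_1>0,\qquad e_0^2+4e_0e_1+e_1^2>2(e_0+e_1),\qquad|\sqrt{e_0}-\sqrt{e_1}|<\sqrt2 .$$

**Corollary D.** *If a compact toric manifold of dimension at least two has an invariant extremal metric, then the complement of any set of its fixed points has a complete extremal metric of finite volume.*

I do not treat intersecting components of $Z$, and I do not prove that $H_u$ is smooth up to $F$. For $n\ge3$, I do not show that PL-stability implies stability. To my knowledge that is open even for $Z=\emptyset$.

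The proof gives estimates for cone metrics that are uniform as the angle tends to zero. The new part is the $C^0$ estimate of §§3–4. The higher estimates of §5 are those of Chen and Cheng [CC], with a weight added. Non-constant coefficients $\alpha_i$ were suggested in [AAS, Rem. 4.18].

## 2. Reference potentials

Choose the extensions $\alpha_i$ positive on $P$. For $0\le\epsilon\le1$ put
$$\psi_\epsilon(t)=\frac{t\log t-(t+\epsilon)\log(t+\epsilon)}\epsilon,\qquad\psi_0(t)=-\log t-1,$$
$$t_i=l_i/\alpha_i,\qquad\rho_i=t_i+\epsilon,\qquad\tau_i=-\psi_\epsilon'(t_i).$$
Then $\epsilon\tau_i=\log(\rho_i/t_i)$, $\ 1/\rho_i\le\tau_i\le1/t_i$, and $\psi_\epsilon(t_i)=-\log\rho_i-t_i\tau_i$. Define
$$v^\circ=\tfrac12|p|^2+\sum_{j\notin I}l_j\log l_j,\qquad v=v_\epsilon=v^\circ+\sum_{i\in I}\alpha_i\psi_\epsilon(t_i).$$
Differentiating gives
$$\nabla v=p+\sum_{j\notin I}(1+\log l_j)\,dl_j-\sum_{i\in I}(\tau_i\,dl_i+\log\rho_i\,d\alpha_i),\tag{2}$$
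$$D^2v=D^2v^\circ+\sum_{i\in I}\frac{\alpha_i\,dt_i^2}{t_i\rho_i}\asymp\sum_{j\notin I}\frac{dl_j^2}{l_j}+\sum_{i\in I}\frac{dl_i^2}{t_i\rho_i}.\tag{3}$$
So $v_0$ is a cusp potential.

For $\epsilon>0$, an *$\epsilon$-potential* is a Guillemin potential for the labels $l_j$ ($j\notin I$) and $l_i/\epsilon$ ($i\in I$). An example is $v_\epsilon$. If $1/\epsilon\in\mathbb N$, these potentials correspond to invariant orbifold Kähler metrics on $X$ with angle $2\pi\epsilon$ along $Z$ [Ab]. A *$0$-potential* is a potential satisfying (1) with $S(u)$ smooth on $P$.

For an $\epsilon$-potential $u$ and smooth $f$,
$$\int_PH_u:D^2f=\mathcal L_{S(u)}(f)+\epsilon\int_Ff .\tag{4}$$
For $\epsilon>0$ this is [D1, Lemma 3.3.5]. In that case $f$ may also contain smooth multiples of $l_j\log l_j$, because $H_udl_j=O(l_j)$. By approximation, (4) holds with "$\le$" for continuous convex $f$ smooth in $P^\circ$. For $\epsilon=0$, cut $f$ off at distance $\delta$ from $F$; by (1) the error is $O(\delta)$.

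From now on, constants are independent of $\epsilon$ and of the scale $r$ used below.

**Collars.** Near one facet $F_i$, $i\in I$, we drop the index on $\alpha,t,\rho,\tau,\mathcal B$. We use affine coordinates $(x,y)$ with $x=l_i$ on a thin collar $\{x\le x_0\}$. A partition of unity gives a smooth vector field $E$ there with $Ex=1$, and with $El_j=0$ wherever $l_j\le\delta_0$, $j\ne i$. Its flow identifies the collar with $[0,x_0]\times F_i$.

Write $v=\alpha\psi_\epsilon(t)+\tilde v$, $\tilde H=(D^2\tilde v)^{-1}$ and $\theta=\alpha\,dt$. On the collar $\tilde H$ is smooth and $\tilde H(\theta,\theta)>0$. Inverting (3) gives
$$H_v=\tilde H-\tilde H\theta\otimes Y,\qquad H_v\theta=\alpha t\rho\,Y,\qquad Y=\frac{\tilde H\theta}{\alpha t\rho+\tilde H(\theta,\theta)}.\tag{5}$$
Hence $H_v$ and $S(v)$ are smooth in $(p,\epsilon)\in P\times[0,1]$. The field $Y$ is smooth and tangent to the other facets, and $\theta(Y)=1+O(t)$.

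**Blocks.** Fix a large $R$, on which constants may depend. A *block* is one of the following:

* the *core* $\{l_i\ge1/R\text{ for all }i\in I\}$, with scale $r=1$;
* a *slab* $\{r/R\le x\le Rr\}$ in a collar, with scale $r\ge\epsilon$;
* a *tip* $\{x\le R\epsilon\}$, with scale $r=\epsilon$.

We rescale slabs and tips by $x=r\tilde x$. Then
$$v+\alpha\log r=\alpha\,\psi_{\epsilon/r}(\tilde x/\alpha)+\tilde v(r\tilde x,y).$$
This is a smooth family of Guillemin potentials in the parameters $(r,\epsilon/r)$, and it remains nondegenerate at $r=0$. So $H_v$ is bounded in every $C^k$ on rescaled blocks.

Apply the Legendre transform to this compact family, unwrapping the angle dual to $x$ on slabs. This gives *uniform charts* for $\omega_v$: local biholomorphisms, in the orbifold sense, from a fixed ball, centred at any point. In them $\omega_v$ is uniformly equivalent to the Euclidean metric, and $\omega_v$ and the torus vector fields are bounded in every $C^k$.

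We use (S1) and (S2) also for a smooth function $a$ in place of $A$. Both are preserved under convex combinations of such functions. If $g\neq0$ is affine on $F_i$, then $g^2/\alpha$ is convex, so (S2) implies
$$\mathcal B_a(g^2)\ge2\int_{F_i}g^2/\alpha>0 .\tag{6}$$
In particular (S2) determines $\alpha$.

**Lemma 1.** *Let $u$ be a $0$-potential and $v=v_0$. Then $a=S(u)$ satisfies (S1). It satisfies (S2) if, on each collar,*
$$\int t^{-3}\,|(H_u-H_v)\theta|^2_{D^2u}<\infty .\tag{7}$$
*In particular $S(v_0)$ satisfies (S1) and (S2).*

*Proof.* Suppose a functional equals $\int h:D^2f$ on smooth $f$, with $h$ locally uniformly positive definite in the interior. Then it is stable, by uniform approximation of convex functions by smooth convex ones. So (S1) follows from (4).

For (S2), rescale and let $r\to0$. By (1), the rescaled $H_u$ have a weak-$*$ subsequential limit $H$ on $(0,\infty)\times F_i$. Work in the rescaled variables, where now $\alpha=\alpha(y)$. By (5) and (7), $H\theta=\alpha t^2\partial_x$. Thus $H=\alpha t^2\partial_x\otimes\partial_x+h$, where $h$ is tangent to the hyperplanes $t=\text{const}$ and has the same $y$-components as $H$.

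Take $0\le\kappa\in C_c^\infty(0,\infty)$ with $\int\kappa=1$, so that $\int t^2\kappa''=2$. Apply (4) to $\kappa(t/r)f(y)$, divide by $r$, and pass to the limit. Since $dx\,dy=\alpha\,dt\,dy$,
$$\mathcal B_a(\alpha f)=2\int_{F_i}f+\iint\kappa\,\alpha\;h:D_y^2f\;dt\,dy .$$
This gives (S2). ∎

## 3. Two integral identities

Let $u$ be an $\epsilon$-potential, $\epsilon\ge0$, with $\|S(u)\|_{C^1}\le C$. Put
$$w=u-v,\quad b=S(u)-S(v),\quad\Lambda=\log\det(H_vD^2u),\quad\|w\|_1=\int_P|w|+\int_{\partial P\setminus F}|w| .$$
Fix a collar and a small scale $r\ge\epsilon$, $r>0$. Let $\zeta\ge0$ be a fixed cut-off with small support, equal to $1$ near $0$.

The first identity will bound $w$ from below.

**Lemma 2.** *Let $0\le\kappa\in C_c^\infty(0,\infty)$. Let $\beta_0''=\kappa$ with $\beta_0=0$ near $0$, and put $\beta(t)=\zeta(t)\,r\beta_0(t/r)$. Then*
$$\int_P\frac{\beta\,|(H_u-H_v)\theta|^2_{D^2u}}{\alpha t^2\rho^2}=\frac1r\int_P\frac{\kappa(t/r)\,w}\alpha+O\Big(1+\|w\|_1+\Big|\log r\int_{F_i}b\alpha^2\Big|\Big).\tag{8}$$

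*Proof.* Let $\gamma''=\beta/(t\rho)^2$, with $\gamma=0$ for large $t$. Then $f=\alpha\gamma(t)$ is smooth and $D^2f=\gamma''\theta^2/\alpha$. Contract $D^2f$ with the matrix identity
$$(H_u-H_v)\,D^2u\,(H_u-H_v)=H_v\,D^2w\,H_v+H_u-H_v .$$
By (4) and (5), the left side of (8) equals $\int\alpha\beta\,D^2w(Y,Y)-\int bf$.

Integrate the first term by parts twice. There are no boundary terms, because $\beta$ vanishes near $F_i$ and $Y$ is tangent to the other facets. Also $(\alpha\beta Y^jY^k)_{jk}=\kappa(t/r)/(r\alpha)+O(1)$.

For the second term, $0\le\gamma\le C/(t+r)$ and $\int bf=\int\gamma(t)\big(\int_{F_i}b\alpha^2+O(t)\big)dt$. ∎

The second identity is of Pohozaev type and will bound $w$ from above. Let $g>0$ be affine on $P$. Let $\chi$ be smooth on $[0,\infty)$, with $\chi(0)=0$ and $\chi=1$ near infinity. If $\epsilon=0$, require $\chi=0$ near $0$. Put
$$m=g\,\chi\big(x/(rg)\big),\qquad V=\zeta(x)\,m\,E .$$
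The field $V$ is tangent to all faces. The Hessian $D^2m=\chi''\,(dx-x\,dg/g)^2/(r^2g)$ is supported in $\{x\le Cr\}$. By (3), $\pm D^2m\le CD^2v$ and $dm^2\le CD^2v$.

Let $M(x)$ be the supremum of $|w|$ over the union of the slice $\{l_i=x\}$ and a fixed large core.

**Lemma 3.** *We have $|\operatorname{div}V|\le C(1+r^{-1}\mathbf 1_{x\le Cr})$, and*
$$\begin{aligned}\mathcal L_{S(u)}\Big(\frac1r\chi'\Big(\frac x{rg}\Big)w\Big)={}&\log\frac1r\int_{F_i}b\alpha g+\int_P\Lambda\operatorname{div}V-\int_P(H_u:D^2m)\,Eu\\&+O\Big(1+\|w\|_1+\int_{x\le x_0}(H_u:D^2v)\big(1+|\log\rho|+M(x)\big)\Big).\end{aligned}\tag{9}$$

*Proof.* Differentiation gives
$$H_u:D^2(Vu)=V\log\det D^2u+2\operatorname{div}V+H_u^{jk}V^l_{jk}u_l .$$
Apply (4) to $Vu$ and subtract the same formula for $v$. Since $Vu$ and $Vv$ vanish on $F$,
$$\mathcal L_{S(u)}(Vw)=\int b\,Vv-\int\Lambda\operatorname{div}V+\int(H_u^{jk}u_l-H_v^{jk}v_l)V^l_{jk}.$$
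We evaluate the terms in turn.

We have $Em=\chi'/r+O(1)$, which gives the bound on $\operatorname{div}V$. Integrating by parts on $P$ and on its facets, the left side equals $-\mathcal L_{S(u)}(r^{-1}\chi'w)+O(\|w\|_1)$.

By (2), $Ev=-\tau+O(1+|\log\rho|)$. Also $\tau\le1/t$ and $\tau=1/t+O(\epsilon/t^2)$. As $r\ge\epsilon$,
$$\int b\,Vv=-\log\frac1r\int_{F_i}b\alpha g+O(1).$$

In $H_u^{jk}V^l_{jk}u_l$, the term with both derivatives on $m$ is $(H_u:D^2m)Eu$. Each other term is at most $C(H_u:D^2v)\,|du(e)|$ in size, where $e$ is one of the following.

* $e=E$, on the support of $\zeta'$, which lies inside the core.
* $e$ is a first or second derivative of $E$. Then $dx(e)=0$, and $dl_j(e)=0$ where $l_j<\delta_0$. So $p\pm ce$ lies in the same slice of $P$ as $p$, for a fixed $c>0$.

In both cases convexity of $u$ gives $|du(e)|\le C(1+|\log\rho|+M(x))$.

The same argument applies to $v$, with $M=0$. Moreover $|(H_v:D^2m)Ev|\le C(t\rho/r^2)/t\le C/r$ on $\{x\le Cr\}$. So the terms in $v$ integrate to $O(1)$. ∎

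## 4. The uniform $C^0$ estimate

Assume (S1) and (S2), and let $1/\epsilon\in\mathbb N$. Let $A^\epsilon=A+O(\epsilon)$ be the affine function for which $\mathcal L_{A^\epsilon}+\epsilon\int_F$ vanishes on affine functions. Consider $\epsilon$-potentials solving
$$S(u)=(1-s)S(v_\epsilon)+sA^\epsilon,\qquad0\le s\le1,\tag{10}$$
with $w=u-v$ orthogonal in $L^2(P)$ to affine functions. By (S2) and Lemma 1,
$$\int_{F_i}b\alpha g=O(\epsilon)\quad\text{for each affine }g.\tag{11}$$

Put $\varphi=u^*-v^*$ and $G=\log(\omega_u^n/\omega_v^n)$. Then $\sup|\varphi|=\sup|w|$ and $\sup G\ge0$. Write $\Delta$ for the Laplacian of $\omega_u$ and $T=\operatorname{tr}_{\omega_u}\omega_v$. We have $\Delta\varphi=n-T$ and $\Delta G=-S(u)+\operatorname{tr}_{\omega_u}\mathrm{Ric}(\omega_v)$. So for a fixed large $\lambda$,
$$\Delta(G-\lambda\varphi)\ge T-C,\qquad\Delta(G+\lambda\varphi)\le C-T.\tag{12}$$
At a minimum of $G+\lambda\varphi$ we have $ne^{-G/n}\le T\le C$. Hence $G\ge-C(1+\sup|w|)$ everywhere.

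**Proposition 4.** *There are $\epsilon_0>0$ and $C$ such that $|w|+|G|\le C$ for all solutions of (10) with $\epsilon\le\epsilon_0$.*

### 4.1 Three lemmas

**Lemma 5.** *For all $r>0$,*
$$\int_{\rho\le r}H_u:D^2v\le Cr,\qquad\int_{\rho\le r}|\Lambda|\le Cr\log(2+\sup|w|).$$

*Proof.* For $r$ bounded below, the first bound is (4) with $f=v$. For $r<\epsilon$ the domain is empty. Otherwise take a smooth convex $\eta$ that vanishes on $(-\infty,0]$ and has slope $1$ on $[1,\infty)$. Put
$$f=\eta\big(v^\circ+\alpha\psi_\epsilon(t)+\alpha\log r+C_1\big).$$
The argument of $\eta$ is convex and equals $\alpha\log(r/\rho)+C_1+O(1)$. For $C_1$ large, $D^2f\ge cD^2v$ on $\{\rho\le r\}$. Also $f$ is supported in $\{\rho\le Cr\}$, and $0\le f\le C+C\log_+(r/\rho)$. So the right side of (4) is at most $Cr$.

Next let $\eta_1(x/r)$ be a cut-off equal to $1$ on $\{\rho\le r\}$. By §2, $(\eta_1H_v^{jk})_{jk}$ is bounded. Integrating $\eta_1H_v:D^2w$ by parts twice gives
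$$\int_{\rho\le r}H_v:D^2u\le Cr(1+\sup|w|).$$
Finally $|\Lambda|\le n\log(H_u:D^2v+H_v:D^2u)$, and Jensen's inequality gives the second bound. ∎

For a convex function $f$ on $P$, define almost everywhere $\Phi_f=(\nabla v)^{-1}\circ\nabla f:P^\circ\to P^\circ$.

**Lemma 6.** *Suppose $|f-v|\le K$ with $K\ge1$, and let $\hat p=\Phi_f(p)$. For $j\notin I$ and $i\in I$,*
$$|\log l_j(\hat p)|\le\frac{CK}{l_j(p)},\qquad\tau_i(\hat p)\le\frac{CK}{t_i(p)},\qquad\frac1{CK}\le\frac{\rho_i(\hat p)}{\rho_i(p)}\le e^{CK}.\tag{13}$$
*On a collar,*
$$|Ef(p)+\tau(\hat p)|\le C\big(K+|\log\rho(p)|\big).\tag{14}$$

*Proof.* Convexity of $f$ gives $v(p)-v(\hat p)-\nabla v(\hat p)\cdot(p-\hat p)\le2K$. Every summand of $v$ contributes a nonnegative amount to the left side.

The summand $l\log l$ contributes $l(p)\log(l(p)/l(\hat p))-l(p)+l(\hat p)$. This gives the first bound.

The summand $\alpha\psi_\epsilon(t)$ contributes $\alpha(p)\int_{\hat t}^t(t-\sigma)\psi_\epsilon''(\sigma)\,d\sigma$. If $\hat t<t/2$, the integral is at least $\frac t2(\tau(\hat p)-2/t)$; otherwise $\tau(\hat p)\le2/t$. This gives the second bound. Since $\psi_\epsilon''(\sigma)\ge(\sigma+\epsilon)^{-2}$, the integral is also at least $\rho/\hat\rho-1-\log(\rho/\hat\rho)$. This gives the third.

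For (14), pair (2) at $\hat p$ with $E(p)$. Use (13) and the fact that $El_j(p)=0$ when $l_j(p)\le\delta_0$. ∎

Put $\Gamma=\sum_{j\notin I}|\log l_j|+\sum_{i\in I}\epsilon\tau_i$. By (3),
$$\log\det D^2v=\Gamma-2\sum_{i\in I}\log\rho_i+O(1).\tag{15}$$

**Lemma 7.** *If in addition $(\Phi_f)_*dp\le e^Kdp$, then $(f-v)/K$ is uniformly bounded in $C^{1/2}$ on rescaled blocks.*

*Proof.* We have $\nabla(f-v)(p)=\nabla v(\hat p)-\nabla v(p)$. By (2) and (13), the rescaled norm of this covector is at most $C(K+\Gamma(\hat p)+\Gamma(p))$. On a tip we use here that $r\tau=\epsilon\tau\le\Gamma$.

For every $r'>0$ we have $\int_{\rho\le r'}e^{\Gamma/2}\le Cr'$. By (13), $\Phi_f$ maps a block of scale $r$ into $\{\rho\le e^{CK}r\}$. So the mean of $e^{\Gamma(\hat p)/2}$ over the block is at most $e^{CK}$. Hence $\Gamma(\hat p)$ has $L^{2n}$ norm at most $CK$ on the rescaled block. Apply Morrey's inequality. ∎

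### 4.2 Proof of Proposition 4

Suppose the proposition fails. Then there are solutions with $\epsilon\to0$ and
$$K:=1+\sup|w|+\sup G\to\infty .$$
We pass to subsequences freely. Then $S(u)\to a$ uniformly, and $a$ satisfies (S1) and (S2) by Lemma 1. The density of $(\Phi_u)_*dp$ is $e^{G\circ\nabla v}$, so Lemma 7 applies to $u$.

**Step 1: $w/K\to0$ locally uniformly on $P\setminus F$.**

A limit $W$ is bounded and convex, so it extends continuously to $P$ [R, Thm. 10.3]. Formula (4) with $f=u$ has left side $n|P|$, and the contribution of $v$ to its right side is bounded. Dividing by $K$ gives $\mathcal L_a(W)=0$. By (S1), $W$ is affine, and by the normalisation $W=0$. In particular $\|w\|_1=o(K)$.

**Step 2: $\sup|w|=o(K)$.**

Take any scales $r\ge\epsilon$ with $r\to0$ in a collar. By Lemma 7, the rescaled functions $w/K$ converge to a bounded convex function $W$ on $(0,\infty)\times F_i$. The convergence is locally uniform, and uniform up to $\tilde x=0$ if $r=\epsilon$. By Step 1 it suffices to show $W=0$.

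For affine $g>0$ put $W_g(y)=W(g(y),y)$, a continuous convex function on $F_i$. Divide (8) by $K$ and use (11). Since $\kappa\ge0$ is arbitrary,
$$\int_{F_i}W_{t\alpha}\ge0\quad\text{for all }t>0.\tag{16}$$

Now use (9) with $\chi$ concave and nondecreasing. We bound its right side.

* The first term is $O(1)$ by (11).
* The second term is $O(\log K)$ by Lemma 5.
* We have $Eu\le CK$, by convexity along the segment from $p$ to $p+cE(p)$, which ends in a fixed core. Since $D^2m\le0$, Lemma 5 bounds the third term above by $CKr$.
* The error is $o(K)$ by Lemma 5, because $M(x)\le K$, and $M(x)=o(K)$ uniformly on $\{x\ge\delta\}$ for each $\delta>0$.

Divide by $K$ and substitute $\tilde x=tg(y)$ in the limit. This gives
$$\int_0^\infty\chi'(t)\,\mathcal B_a(g\,W_{tg})\,dt\le0.\tag{17}$$

Take $g=\alpha$. By (S2) and (16), $\mathcal B_a(\alpha W_{t\alpha})\ge2\int W_{t\alpha}\ge0$. The support of $\chi'$ can be arbitrarily large. So every $W_{t\alpha}$ is affine with integral zero.

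For fixed $y$, the function $t\mapsto W_{t\alpha}(y)$ is bounded and convex on $(0,\infty)$, hence nonincreasing. Its integral in $y$ is constant, so it is constant. Thus $W=W(y)$ is affine and $\mathcal B_a(\alpha W)=0$.

Finally, (17) with $g=\alpha+\delta W$ and small $\delta>0$ gives $\mathcal B_a(W^2)\le0$. By (6), $W=0$.

**Step 3: an Alexandrov–Bakelman–Pucci inequality.**

Put $M=1+\sup|w|=o(K)$ and $h=G-\lambda\varphi$. Then $\sup h=K+o(K)$ and $|h|\le2K$. Define
$$N=(v^*-h)^*,\qquad z=N-v .$$
Then $N$ is continuous and convex on $P$, $|z|\le2K$, and $\sup z=\sup h$.

Suppose $\xi=\nabla N(p)$ exists. Then $\xi$ minimises $v^*-h-\langle p,\cdot\rangle$. Hence $z(p)\le h(\xi)$, $\ \nabla(v^*-h)(\xi)=p$, and $D^2(v^*-h)(\xi)\ge0$. By (12), $\Delta(v^*-h)\le C$. So $\det D^2(v^*-h)\le C\det D^2u^*$ at $\xi$. The area formula gives
$$(\Phi_N)_*dp\le C\,(\Phi_u)_*dp.$$
Thus Lemmas 6 and 7 apply to $N$, with $2K$ in place of $K$.

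Put $\mathcal E=\{z>K/2\}$ and $\mathcal D=\{G\circ\nabla u>K/3\}$. On $\mathcal E$ we have $G\circ\nabla N>K/3$. So for every Borel function $\Theta\ge0$,
$$\int_{\mathcal E}\Theta\circ\Phi_N\le C\int_{\mathcal D}\Theta\circ\Phi_u .\tag{18}$$

Next,
$$G(\nabla u(p))=\log\det D^2v(\Phi_up)-\log\det D^2v(p)-\Lambda(p).$$
Fix $0<\delta<\delta_0$. If $l_j(p)\ge\delta$ for all $j\notin I$ and $t_i(p)\ge\epsilon$ for all $i\in I$, then (13) and (15) bound this by $CM/\delta-\Lambda(p)$. So eventually $\mathcal D\subset\mathcal D_1\cup\mathcal D_2\cup\mathcal D_3$, where
$$\mathcal D_1=\{\min_{j\notin I}l_j<\delta\},\qquad\mathcal D_2=\{\min_{i\in I}t_i<\epsilon\},\qquad\mathcal D_3=\{\Lambda<-K/4\}.$$
On $\mathcal D_3$ we have $H_u:D^2v\ge e^{K/4n}$, so Lemma 5 gives
$$|\mathcal D_3\cap\{\rho\le r\}|\le Cre^{-K/4n}.\tag{19}$$
As $\delta$ is arbitrary, $|\mathcal D|\to0$. By (18), $|\mathcal E|\to0$.

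**Step 4: a weighted version of $|\mathcal E|\to0$.**

Call $\mathcal W=\{x_1\le x\le x_2\}$ a *window* if $0\le x_1\le x_2\le x_0$ and $\log\frac{x_2+\epsilon}{x_1+\epsilon}\le K$. We claim that, uniformly over windows,
$$\int_{\mathcal E\cap\mathcal W}\tau\circ\Phi_N=o(K).\tag{20}$$

Points with $t\circ\Phi_N\ge x_2+\epsilon$ contribute at most $C$. At the other points, (13) gives
$$\frac{x_1+\epsilon}{CK}\le\rho\circ\Phi_N\le2(x_2+\epsilon).$$
By (18) and (13), they contribute at most $C\int_{\mathcal D\cap\mathcal W'}\tau\circ\Phi_u$. Here $\mathcal W'\subset P$ is a set on which $\log(x+\epsilon)$ ranges over an interval of length at most $CK$.

Outside the collar, $\tau\circ\Phi_u\le CM$ by (13). Inside it, (14) gives $\tau\circ\Phi_u\le\tau-Ew+C(M+|\log\rho|)$. So along a flow line of $E$,
$$\int_{x'}^{x''}\tau\circ\Phi_u\,dx\le CM+C\log\frac{x''+\epsilon}{x'+\epsilon}.$$
The three parts of $\mathcal D$ in the collar contribute as follows.

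* $\mathcal D_1$ is a union of flow lines of transverse measure $O(\delta)$. It contributes at most $C\delta K$.
* $\mathcal D_2$ lies in $\{x\le C\epsilon\}$. It contributes at most $CM$.
* On $\mathcal D_3\setminus\mathcal D_2$ we have $\tau\circ\Phi_u\le CM/\rho$. Summing (19) over $O(K)$ dyadic scales gives at most $CKMe^{-K/4n}$.

Since $\delta$ is arbitrary and $M=o(K)$, (20) follows.

**Step 5: conclusion.**

In the flow coordinates of a collar, put $J(x)=\int_{F_i}(z-K/2)_+\,dy$. By (14), applied to $N$ and to $v$,
$$-Ez\le\tau\circ\Phi_N-\tau+C(K+|\log\rho|).$$
Integrate over $\mathcal E\cap\mathcal W$. Use (20), $|\mathcal E|\to0$, $\ \tau\ge c/(x+\epsilon)$ and $z\le2K$. Uniformly over windows,
$$J(x_1)-J(x_2)+\frac cK\int_{x_1}^{x_2}\frac{J(x)\,dx}{x+\epsilon}\le o(K).\tag{21}$$
Also $J(x_0)=o(K)$, by Lemma 7 and $|\mathcal E|\to0$.

Let $x_1$ maximise $J$, and take the longest window starting at $x_1$. Applying (21) to its initial segments gives $J\ge J(x_1)-o(K)$ on the whole window. If the window reaches $x_0$, then $J(x_1)=o(K)$. Otherwise its logarithmic length is $K$, and (21) gives $cJ(x_1)\le o(K)$. So $\sup J=o(K)$ on every collar.

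But $\sup z=K+o(K)$. By Lemma 7, $z>3K/4$ on a relative ball of fixed radius in some rescaled block. So either $|\mathcal E|\ge c$, or $\sup J\ge cK$ on some collar. Both are impossible. ∎

## 5. Higher estimates

**Proposition 8.** *For $\epsilon\le\epsilon_0$, the solutions of (10) satisfy $C^{-1}\omega_v\le\omega_u\le C\omega_v$, and $\varphi$ is bounded in every $C^k$ in the uniform charts.*

*Proof.* We follow [CC, Part I].

*Integral bounds.* Let $U=\operatorname{tr}_{\omega_v}\omega_u$, and let $\Delta_0$ be the Laplacian of $\omega_v$. Since $G$ is bounded, $U\ge c$ and $cU^{1/(n-1)}\le T\le CU^{n-1}$.

Fix $k\ge1$ and $r>0$; constants may depend on $k$. Define $\beta$ by $e^{k\beta}=r/(\rho+r)^2$, composed with the moment map of $\omega_v$. Then $\partial\bar\partial\beta$ is bounded in the uniform charts, and $\int e^{k\beta}\omega_v^n\le C$.

Put $f=Ue^{-q(G+\lambda\varphi)+\beta}$ with $q\ge k+1$. The Aubin–Yau inequality and (12) give
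$$\Delta\log f\ge U^{-1}\Delta_0G+(q-C)T-Cq .\tag{22}$$
Let $B=(1-q)G-q\lambda\varphi+\beta$. Then $f^kU^{-1}\omega_u^n=f^{k-1}e^B\omega_v^n$, and $(q-1)\Delta_0G\ge-\Delta_0B-CqU$. Integrating by parts and completing the square,
$$-\int f^{k-1}e^B\Delta_0B\,\omega_v^n\ge-\frac{k^2}4\int f^{k-1}e^B|\partial\log f|_{\omega_v}^2\,\omega_v^n\ge-\frac{k^2}4\int f^k|\partial\log f|^2_{\omega_u}\,\omega_u^n .$$
Integrate (22) against $f^k\omega_u^n$. The left side becomes $-k\int f^k|\partial\log f|^2_{\omega_u}\omega_u^n$, which absorbs the gradient term above.

For large $q$ we obtain $\int f^kT\omega_u^n\le C\int f^k\omega_u^n$. Since $T\ge cU^{1/(n-1)}$, this implies $\int e^{k\beta}U^k\omega_v^n\le C$. Hence $\int_{\rho\le r}U^k\omega_v^n\le Cr$ for all $r$. By torus invariance, $U$ and $T$ are bounded in every $L^k$ on the uniform charts.

*Pointwise bounds.* In a chart, let $\hat G$ be the logarithm of the determinant of $\omega_u$, and now let $U$ be its Euclidean trace. Norms refer to $\omega_u$. The function $\hat G$ is bounded, $\Delta\hat G=-S(u)$, and $\mathrm{Ric}(\omega_u)=-i\partial\bar\partial\hat G$. Bochner's formula gives
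$$e^{-\hat G/2}\Delta\big(e^{\hat G/2}|\partial\hat G|^2\big)=\big|\hat G_{,jk}+\tfrac12\hat G_j\hat G_k\big|^2+|\partial\bar\partial\hat G|^2+\tfrac12\Delta\hat G\,|\partial\hat G|^2+2\operatorname{Re}\langle\partial\Delta\hat G,\partial\hat G\rangle .$$
The torus fields are bounded in the chart, so $|\partial S(u)|^2\le CU$. Concavity of $\log\det$ gives $\Delta U\ge-U|\partial\bar\partial\hat G|$. Therefore $Q=e^{\hat G/2}|\partial\hat G|^2+U$ satisfies
$$\Delta Q\ge-CUQ .$$

Let $\eta$ be a cut-off. Testing $\Delta\hat G=-S(u)$ against $\eta^2\hat G$ bounds $Q$ locally in $L^1$. Testing the inequality for $Q$ against $\eta^2Q^{2q-1}$, $q\ge1$, gives
$$\int|\partial(\eta Q^q)|^2\le Cq\int\big(\eta^2U+T|d\eta|^2_{\rm eucl}\big)Q^{2q}.$$
We have $|\cdot|^2_{\rm eucl}\le U|\cdot|^2$ on covectors, and $U,T$ are bounded in every $L^k$. So the Hölder and Sobolev inequalities give fixed exponents $\nu_1>\nu_2>2$ with
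$$\|\eta Q^q\|_{L^{\nu_1}}\le Cq\,(1+\|d\eta\|_\infty)\,\|Q^q\|_{L^{\nu_2}(\operatorname{supp}\eta)}.$$
Moser iteration bounds $Q$ on a smaller ball.

Thus $\omega_u\asymp\omega_v$ and $\hat G$ is Lipschitz. A plurisubharmonic function with bounded Laplacian and positive Hölder continuous Monge–Ampère density has interior $C^{2,\gamma}$ bounds [W]. Schauder estimates, applied alternately to $\Delta\hat G=-S(u)$ and to the Monge–Ampère equation, give the rest. ∎

## 6. Proofs of Theorems A and B

**Lemma 9.** *Let $v=v_0$. Let $\omega_u$ be an invariant Kähler metric on $X\setminus Z$ with $\omega_u\asymp\omega_v$ and $u^*-v^*=o(|\xi|)$. Then $u$ is a potential satisfying (1), and $u-v$ has bounded gradient on rescaled slabs.*

*Proof.* The growth condition gives $\nabla u^*(\mathbb R^n)=P^\circ$. Hence, for every $j$,
$$l_j(\nabla u^*(\xi))=\int_{-\infty}^0D^2u^*(\xi+\sigma\,dl_j)(dl_j,dl_j)\,d\sigma ,$$
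and likewise for $v$. So $l_j\circ\Phi_u\asymp l_j$. In particular the moment map is proper onto $P\setminus F$, and smoothness of $\omega_u$ gives Guillemin's conditions there. Since $D^2u\asymp(D^2v)\circ\Phi_u$, the remaining claims follow from (3) and (2). ∎

**Theorem A: existence.** Fix $\epsilon\le\epsilon_0$. At $s=0$, $v_\epsilon$ solves (10). The set of $s$ for which (10) is solvable is closed, by Proposition 8.

It is also open. As an equation for $\varphi$ on the compact orbifold, (10) linearises at a solution to minus the Lichnerowicz operator. On invariant functions, its kernel and cokernel are the affine functions of the moment map. So the implicit function theorem solves (10) for nearby $s$ up to an affine error. That error vanishes, by (4) applied to affine $f$.

At $s=1$ we obtain extremal cone metrics. As $\epsilon\to0$, $\omega_{v_\epsilon}\to\omega_{v_0}$ smoothly on compact subsets of $X\setminus Z$. By Proposition 8, a subsequence of the cone metrics converges to a metric
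$$\omega_u=\omega_{v_0}+i\partial\bar\partial\varphi\asymp\omega_{v_0},\qquad S(u)=A,\tag{23}$$
with $\varphi$ and all its derivatives bounded with respect to $\omega_{v_0}$. So the curvature is bounded, $u-v_0$ is bounded, and $u$ is a cusp potential by Lemma 9.

**Theorem A: necessity.** Let $u$ be an extremal cusp potential, and let $v=v_0$ have the same type. By Lemma 1, $S(u)=A$ and (S1) holds.

The functions $w$, $\Lambda$ and $H_u:D^2v$ are bounded, and $|Eu|\le C/x$ by convexity. Use (9) with $g=\alpha$. Every term except $\log(1/r)\int_{F_i}b\alpha^2$ stays bounded as $r\to0$. So $\int_{F_i}b\alpha^2=0$. The right side of (8) is therefore bounded, and Fatou's lemma gives (7). Lemma 1 now gives (S2).

**Theorem A: uniqueness.** By (6), two extremal cusp potentials $u,u'$ have the same type. Apply (4) for both potentials to $u-u'$, cut off at distance $\delta$ from $F$, and subtract. The cut-off errors are $O(\delta)$, because on a rescaled slab $u-u'$ is a difference of bounded convex functions, whose gradients are bounded in $L^1$. Hence
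$$\int(H_u-H_{u'}):D^2(u-u')=0.$$
The integrand is negative wherever $D^2u\ne D^2u'$. So $u-u'$ is affine. It follows that the whole sequence of normalised cone metrics converges. ∎

**Theorem B.** For constant $\alpha_i$, (S2) says exactly that $A_i=A|_{F_i}+2/\alpha_i$ and that $\mathcal B_{A_i,i}$ is stable. For constant $\alpha_i$, the metric $\omega_{v_0}$ is of Poincaré type in $[\omega_0]$, by [AAS, Thm. 4.15 and Rem. 4.18(1)]. By (23), so is $\omega_u$. This proves sufficiency.

Necessity is essentially [AAS, Thm. 4.11]; here is a direct proof. Let $\omega_u$ be invariant, extremal and of Poincaré type. Take $v=v_0$ with all $\alpha_i=1$. Lemma 9 applies, so $S(u)=A$ by Lemma 1. On the slab of scale $r$ we have $w=c(r)+O(1)$, for a constant $c(r)=O(|\log r|)$.

By Lemma 1 for $v_0$, $\int_{F_i}b=2|F_i|-\mathcal B_A(1)$. So (9) with $g=1$ reads
$$\mathcal B_A(1)\,c(r)=\big(2|F_i|-\mathcal B_A(1)\big)\log(1/r)+O(1).$$
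Equivalently, $\mathcal B_A(1)\,u=2|F_i|\log(1/x)+O(1)$ on the collar. Since $u$ is bounded below, $\mathcal B_A(1)>0$. So $u$ is a cusp potential of constant type, and Theorem A applies. ∎

## 7. Surfaces

The next result is due to Donaldson [D1] when $A>0$; see Wang and Zhou [WZ] for compact toric surfaces. Here $A$ may change sign and the boundary measure vanishes on $F$, so we give a proof.

**Proposition 10.** *If $n=2$ and $\mathcal L_A$ is PL-stable, then it is stable.*

*Proof.* By approximation, $\mathcal L_A\ge0$ on continuous convex functions. Suppose that $\mathcal L_A(f)=0$ for such an $f$ that is not affine.

A *contact set* is a set $\{f=\ell\}$ with $\ell\le f$ affine. At an interior point $p$ of differentiability, let $C(p)$ be the contact set of the tangent plane. We use the following elementary fact.

$(*)$ If $f$ is affine on a segment, a contact set containing a relative interior point of that segment contains all of it.

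The measure $A_+dp$ is dominated, on convex functions, by $A_-dp$ plus the boundary measure. By Strassen's theorem [St], these two measures are the marginals of a measure $\pi$ on pairs $(p,q)$ under which the conditional mean of $q$ is $p$. Since $\int(f(q)-f(p))\,d\pi=0$, we have $q\in C(p)$ almost surely.

*Claim: no contact set has an extreme point in $P^\circ$.*

Suppose one does. By Straszewicz's theorem [R, Thm. 18.6], arbitrarily near that point there is a $p_0$ such that, after subtracting an affine function, $f(p_0)=0$ and $f>0$ elsewhere. If $A(p_0)>0$, then $\mathcal L_A(\max(f,\delta))<0$ for small $\delta>0$, which is impossible. So no contact set has an interior extreme point in $\{A>0\}$, and $A(p_0)\le0$.

As $\int_PA>0$, the function $A$ is not constant. Choose affine coordinates $(s,y)$ with $A=s$. Choose $a>-s(p_0)$, close to $-s(p_0)$, such that:

* $f$ attains its minimum over the line $\{s=-a\}$ at an interior point $z$;
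* for almost every $z'\in P$ on this line, $C(z')$ is defined and meets $\{s>0\}$.

The second condition holds for almost all $a>0$, by the coupling and Fubini's theorem.

*(i) There is $b>a$ such that $C(z')$ reaches $\{s=b\}$ for all such $z'$ near $z$.*

The maximum $b'>0$ of $s$ on $C(z')$ is attained at an extreme point $e$, so $e\in\partial P$. Either $b'=\max_Ps$, or $e$ is an end of the chord $P\cap\{s=b'\}$, say the upper end. Let $\Omega$ be the convex set of points of $P$ with $-a\le s\le b'$ that lie in or above $C(z')$.

For almost every $p\in\Omega$, either $C(p)=C(z')$ or $f_y(p)>f_y(z')$. In the second case $C(p)$ lies weakly above $C(z')$. It could cross $\{s=b'\}$ only at $e$, which $(*)$ forbids. So $C(p)\subset\Omega\cup\{s<-a\}$. The same holds for $C(q)$ for almost every $q\in\Omega$. Therefore
$$\int_\Omega(b'-s)A_+=\int_{p\in\Omega}(b'-s(q))\,d\pi\ge\int_\Omega(b'-s)A_- .$$
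That is, $\int_{-a}^{b'}(b'-s)\,s\,J(s)\,ds\ge0$, where $J(s)$ is the vertical width of $\Omega$.

The function $J$ is concave, and $J(-a)\ge c>0$ uniformly in $z'$. Write $J=J(-a)\frac{b'-s}{a+b'}+\tilde J$. Then $\tilde J\ge0$ and $\tilde J/(s+a)$ is nonincreasing, so $s\tilde J(s)\le s(s+a)\tilde J(0)/a$. Integrating,
$$0\le\frac{J(-a)\,(b'-3a)}{a+b'}+\frac{\tilde J(0)\,(b'-a)}a .$$
This bounds $b'-a$ below by a positive constant, which proves (i).

*(ii) Contradiction.*

Let $z'\to z$ from above and from below. We obtain supporting functions $\ell^\pm$ at $z$, with $\ell^-_y\le0\le\ell^+_y$, whose contact sets $C^\pm$ reach $\{s=b\}$.

A supporting function at $z$ that depends only on $s$ is positive at $z$ and nonpositive at $p_0$. So it is negative for $s>0$, where it cannot touch $f$. Hence $\ell^-_y<0<\ell^+_y$. Applying the same remark to a convex combination of $\ell^\pm$ gives $C^+\cap C^-\subset\{s\le0\}$.

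Now let $\Omega$ be the closed gap between $C^-$ and $C^+$ over $-a\le s\le b$. Its width $J$ is convex, $J(-a)=0$, and $J>0$ for $s>0$. So $J/(s+a)$ is nondecreasing. As $b>a$, it follows that
$$\int_\Omega(b-s)\,s>0 .$$

On the other hand, for almost every $p\in\Omega$ we have $\ell_y^-<f_y(p)<\ell_y^+$. So $C(p)$ lies between $C^-$ and $C^+$, and by $(*)$ it cannot cross $\{s=-a\}$. Hence $C(p)\subset\Omega\cup\{s\ge b\}$. Moreover $\Omega\cap\{s<b\}$ misses $\partial P$, because $\Omega$ lies in a triangle in $P$ with vertex $z$ and base on $\{s=b\}$. Therefore
$$\int_\Omega(b-s)A_+\le\int_{p\in\Omega}(b-s(q))_+\,d\pi\le\int_\Omega(b-s)A_- .$$
This contradicts the previous inequality and proves the Claim.

By the Claim, a contact set through an interior point is the convex hull of points of $\partial P$. It is not all of $P$, so its boundary contains a chord passing through $P^\circ$. By $(*)$, no contact set has points strictly on both sides of this chord.

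Let $\ell\neq0$ be an affine function vanishing on the chord. Then $\ell_+$ is affine on every $C(p)$, so $\mathcal L_A(\ell_+)=0$ by the coupling. This contradicts PL-stability. ∎

**Proof of Theorem C.** On an interval, $A_i=2/L_i$ and $\mathcal B_{A_i,i}$ is stable. So (a) follows from Theorem B and Proposition 10.

For (b) it remains to make (S2) explicit. Rescale $F_i$ to $[0,1]$, replacing $A$ by $L_iA$ and $\alpha$ by $\alpha/L_i$. In the basis $1-y,\ y$, the form $\mathcal B_A(gg')$ has matrix
$$\begin{pmatrix}e_0+\mu&\mu\\\mu&e_1+\mu\end{pmatrix},\qquad\mu=\frac{e_0+e_1}2-1 .$$
Its determinant is $D=\frac12(e_0^2+4e_0e_1+e_1^2)-e_0-e_1$. By (6), (S2) requires $D>0$. Vanishing on affine functions then means $\alpha=(e_1(1-y)+e_0y)/D$, which is positive exactly when $e_0,e_1>0$. For this $\alpha$, integration by parts gives
$$\mathcal B_A(\alpha f)-2\int_0^1f=\frac1D\int_0^1y^2(1-y)^2\Big(\frac{e_1}y+\frac{e_0}{1-y}-\frac{(e_0-e_1)^2}2\Big)f''\,dy .$$
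So (S2) holds exactly when the bracket is positive on $(0,1)$. Its minimum is $(\sqrt{e_0}+\sqrt{e_1})^2-\frac12(e_0-e_1)^2$, which is positive if and only if $|\sqrt{e_0}-\sqrt{e_1}|<\sqrt2$. ∎

## 8. Proof of Corollary D

Let $P_0$ be the polytope of the given extremal metric. Blow up the chosen fixed points with size $\delta$, and let $F$ be the union of the new facets. The function $A$ of this pair converges to that of $P_0$ as $\delta\to0$. We check (S1) and (S2) for small $\delta$.

Suppose (S1) fails along a sequence $\delta\to0$. Then there are convex $f_\delta\ge0$, vanishing at a fixed interior point $o$, with $\int f_\delta=1$ and $\mathcal L_A(f_\delta)\le0$. Their integrals over $\partial P\setminus F$ are therefore bounded.

No mass of $f_\delta$ escapes to the boundary. Near a cut vertex, each slice $\Sigma_s$ parallel to the cut is a simplex of size $s$, and $\int_{\Sigma_s}f_\delta\le Cs\int_{\partial\Sigma_s}f_\delta$. Elsewhere we use that $f_\delta$ increases along rays from $o$.

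So a subsequence converges to a convex $f\ge0$ with $f(o)=0$ and $\int f=1$. This $f$ is not affine. Take its boundary values to be the radial limits. By Fatou's lemma, the functional of $P_0$ is nonpositive on $f$. But (4) on $P_0$, applied to smoothings of $f(o+\lambda(p-o))$ with $\lambda\uparrow1$, shows that it is positive. This proves (S1).

For (S2), rescale $F_i$ to the standard simplex $\Sigma$, and rescale $\alpha$ accordingly. Then $\mathcal B_A(f)=\int_{\partial\Sigma}f-\delta\int_\Sigma Af$. At $\delta=0$ the form $\mathcal B_A(gg')$ is positive definite on affine functions. So vanishing on affine functions determines $\alpha=\alpha_0+O(\delta)$, where $\alpha_0=2|\Sigma|/|\partial\Sigma|$.

Let $f\ge0$ be convex and vanish at the barycentre. Its mean over $\Sigma$ is at most $\frac{n-1}n$ times its mean over $\partial\Sigma$. Therefore
$$\mathcal B_A(\alpha f)-2\int_\Sigma f\ge\Big(\frac{\alpha_0}n-O(\delta)\Big)\int_{\partial\Sigma}f .$$
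So (S2) holds, and Theorem A applies. ∎
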